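# Exponential mixing for Lorenz attractors without a smooth stable foliation, and the sharp regularity threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $C^2$ geometric Lorenz attractor mixes exponentially, with no assumption on the smoothness of its stable foliation. More generally, a $C^{1+\alpha}$ singular hyperbolic attractor satisfying a generic topological condition at an equilibrium mixes exponentially if its Lyapunov exponents satisfy $\alpha>\chi^u/|\chi^s|$. In dimension three this threshold is sharp: below it, a generic $C^{1+\alpha}$ time change destroys exponential mixing. This disproves a conjecture of Araújo and Varandas.

## 1. Introduction

Let $X$ be a $C^{1+\alpha}$ vector field, $0<\alpha\le1$, on a closed manifold $M$, with flow $\varphi_t$. A *singular hyperbolic attractor* is a transitive attracting set $\Lambda$, not a single orbit, with hyperbolic equilibria and a dominated splitting $E^s\oplus E^{cu}$. Here $E^s$ is uniformly contracted, $\dim E^{cu}=2$, and area in $E^{cu}$ is uniformly expanded.

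Such an attractor has a unique physical measure $\mu$. Its exponents in $E^{cu}$ are $0$ and $\chi^u>0$. Let $\chi^s<0$ be its largest exponent in $E^s$. We call $\mu$ *exponentially mixing* if, for some $C,c>0$,
$$\Big|\int u\cdot v\circ\varphi_t\,d\mu-\int u\,d\mu\int v\,d\mu\Big|\le Ce^{-ct}\|u\|_{C^1}\|v\|_{C^1}\qquad(t\ge0,\ u,v\in C^1(M)).\tag{1.1}$$
By mollification this is equivalent to exponential decay for Hölder observables.

### Previous results

- Araújo and Varandas [AV] proved (1.1) for an open set of geometric Lorenz attractors with a $C^2$ stable foliation. Their Conjecture 2 asserts that $C^{1+\alpha}$ Lorenz attractors have robust exponential decay of correlations.
- Araújo and Melbourne [AM16, AM17], building on [AMV], weakened the requirement to a $C^{1+\varepsilon}$ stable foliation. This covers the classical Lorenz attractor. Araújo and Trindade [AT] extended the result to open sets of singular hyperbolic attracting sets with smooth stable foliation.
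- In general the stable foliation is only Hölder. In that case [AM19] proves *superpolynomial* mixing for an open and dense set of attractors, and describes exponential mixing as seeming "beyond current techniques".
- The preprint [Ar] announces exponential mixing after a suitable $C^1$-small time change. Its reduction requires the roof function to remain $C^1$ after being made constant on stable leaves, a step we could not verify. We do not use it, and its statements do not contain ours.
- For $C^\infty$ Anosov flows in dimension three, mixing implies exponential mixing (Tsujii and Zhang [TZ]).

### New results

The *weak stable leaf* $W^{cs}(z)$ is the union of the strong stable manifolds of the points on the orbit of $z$. Our topological hypothesis is:

**(N)** There are an equilibrium $\sigma\in\Lambda$ and a point $z\in W^u(\sigma)\setminus\{\sigma\}$ such that the closures of $W^s(\sigma)$ and of $W^{cs}(z)$ both contain $\Lambda$.

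By a *geometric Lorenz attractor* we mean a three-dimensional singular hyperbolic attractor with one equilibrium and the usual global cross-section, whose quotient map is locally eventually onto, as in [AV, LMP]. That is, the quotient map $f:[-1,1]\setminus\{0\}\to[-1,1]$ has two increasing branches, $f(0^\pm)=\mp1$, $f(1)\in(0,1)$, and every open interval has an iterate containing $(0,1)$. Then $0$ and $f(1)$ have dense preimages, so (N) holds.

**Theorem A.** *Let $\Lambda$ be a singular hyperbolic attractor of a $C^{1+\alpha}$ vector field, in any dimension. If (N) holds and $\chi^u+\alpha\chi^s<0$, then $\mu$ is exponentially mixing.*

**Theorem B.** *Let $\dim M=3$.*

1. *Every singular hyperbolic attractor of a $C^2$ vector field satisfying (N) is exponentially mixing. In particular, every $C^2$ geometric Lorenz attractor is exponentially mixing.*
2. *Let $k\ge2$. Let $\mathcal U$ be an open set of $C^k$ vector fields with a common trapping region whose maximal invariant set is a singular hyperbolic attractor containing an equilibrium. Then exponential mixing holds on a subset of $\mathcal U$ that is $C^k$-dense and relatively $C^1$-open.*

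For a function $\psi>-1$, the time change $X_\psi=X/(1+\psi)$ preserves the probability measure $\mu_\psi$ proportional to $(1+\psi)\mu$.

**Theorem C.** *Let $X$ be any $C^2$ vector field on a closed 3-manifold. Let $\mu$ be a non-atomic ergodic measure with exponents $\chi^s<0<\chi^u$, and let*
$$0<\alpha<\min\{\chi^u/|\chi^s|,\ |\chi^s|/\chi^u\}.$$
*Let $O$ be open with $\mu(O)>0$. For a residual set of $\psi>-1$ in the $C^{1+\alpha}$-closure of $C^2_c(O)$, the measure $\mu_\psi$ is not exponentially mixing for $X_\psi$.*

**Corollary D.** *For a $C^2$ geometric Lorenz attractor, the number $\alpha_*=\chi^u/|\chi^s|$ lies in $(0,1)$.*

- *If $\alpha>\alpha_*$, every $C^{1+\alpha}$ time change sufficiently $C^1$-close to $X$ mixes exponentially.*
- *If $\alpha<\alpha_*$, there are time changes arbitrarily $C^{1+\alpha}$-close to $X$ that do not.*

The latter time changes have the same Poincaré map as $X$, and can be taken equal to $X$ near the equilibrium. So Conjecture 2 of [AV] is false for small $\alpha$.

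Theorem C also applies to the geodesic flow of a closed hyperbolic surface. For every $\alpha<1$ it gives a volume-preserving $C^{1+\alpha}$ Anosov flow that is mixing, by the Anosov alternative, but not exponentially mixing.

We do not treat the endpoint $\alpha=\alpha_*$, attractors violating (N), or $\dim E^{cu}>2$.

### Method

The exponent condition makes the stable holonomy differentiable at almost every point, with quantitative bounds (§3). This is a form of nonuniform centre bunching, cf. [ABW].

The equilibrium forces the resulting slopes to be nontrivial (§4). The use of the equilibrium as a source of non-integrability comes from [LMP, AMV]. Without a smooth foliation it requires a growth lemma, which we prove in Liao's rescaled metric (see [GY]).

A drift argument in the style of [HM] shows that the slopes do not concentrate (§5). One oscillatory integral, as in [T, BE], then gives a Dolgopyat-type estimate [D] (§6). Theorem B and Corollary D are proved in §7, and Theorem C in §8.

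## 2. The Markov model

Embed $M$ in a Euclidean space, and extend $\varphi_t$ to a tubular neighbourhood by composing with the nearest-point projection. Write $p_t=\varphi_t(p)$. The positive constants $C,c,\eta$ may change from line to line, and $|\cdot|_\eta$ denotes the Hölder seminorm. In §§2–6 we assume the hypotheses of Theorem A.

We use the following structure theory from [AM19, §§2–9], which is developed there for $C^r$ vector fields with $r>1$. See also [APPV, AT].

**(F1)** A forward invariant neighbourhood of $\Lambda$ carries a Hölder, invariant, uniformly contracted foliation by discs $W^{ss}_{\rm loc}(p)$, tangent to a continuous extension of $E^s$. On $\Lambda$ we have $X\in E^{cu}$. At each equilibrium, $DX|E^{cu}$ has eigenvalues $\lambda_s,\lambda_u$ with $-\lambda_u<\lambda_s<0<\lambda_u$.

**(F2)** Weak stable holonomies between transverse arcs with Hölder tangents are $C^{1+\eta}$.

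**(F3)** There is a finite union $\Sigma$ of cross-sections whose interior is met at an unbounded set of times by every regular orbit in $\Lambda$ that does not connect equilibria. For a large $T_1$, the map "first hit of $\Sigma$ after time $T_1$" preserves the local weak stable leaves. Its quotient $\bar f$ acts on a finite union of intervals, has finitely many monotone branches, and satisfies $|\bar f'|\ge2$.

**(F4)** There are an interval $I$, a countable partition of $I$ (mod 0) into intervals $I_a$, and integers $n_a$ such that $F=\bar f^{\,n_a}:I_a\to I$ is a diffeomorphism. The inverse branches $h_a$ satisfy $\sup_a\big|\log|h_a'|\big|_\eta<\infty$, and $\sum_{n_a=n}|I_a|\le Ce^{-cn}$. Almost every leaf in $I$ consists of $\mu$-generic points.

We also use the standard fact that the dominated bundle $E^{cu}$ is Hölder on $\Lambda$.

Call $(p,q)$ a *stable pair of size $L$* if $q_L\in W^{ss}_{\rm loc}(p_L)$. Let $\gamma:I\to M$ be a compact $C^{1+\eta}$ arc transverse to the weak stable leaves. A *local branch* on a compact interval $J\subset I$ consists of a $C^{1+\eta}$ embedding $h:J\to I$ and a Hölder function $r:J\to\mathbb R$ such that
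$$\big(\gamma(x),\ \varphi_{r(x)}\gamma(hx)\big),\qquad x\in J,$$
are stable pairs of bounded size.

A *model* is such an arc $\gamma$ together with countably many branches $(h_a,r_a)$, defined on all of $I$ and of uniformly bounded size, with the following properties. We put $\bar r_a=\sup r_a$.

- **(M1)** The intervals $h_a(I)$ partition $I$ mod 0, $|h_a'|\le\frac12$, and $\big|\log|h_a'|\big|_\eta\le C$.
- **(M2)** $r_a\ge1$, $\ |r_a|_\eta\le e^{C\bar r_a}$, and $e^{-Cr_a}\le|h_a'|\le e^{-cr_a}$.
- **(M3)** $\sum_a\|h_a'\|_\infty^{1-\varepsilon_0}<\infty$ for some $\varepsilon_0>0$.
- **(M4)** The point $\gamma(x)$ is $\mu$-generic for almost every $x$.

For a word $w=(a_1,\dots,a_n)$ put
$$x_0=x,\qquad x_j=h_{a_j}x_{j-1},\qquad h_w(x)=x_n,\qquad r_w(x)=\sum_{j=1}^nr_{a_j}(x_{j-1}).$$
By stable contraction, the branches $(h_w,r_w)$ have uniformly bounded size. The words of a fixed length again form a model.

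**Lemma 1.** *A model exists.*

*Proof.* Let $\gamma$ be a curve in the unstable cone of $\Sigma$, parametrised by the leaf coordinate in $I$. Define $r_a$ as the return time along the branch $a$, plus the Hölder time lag between $\Sigma$ and the strong stable leaves through $\gamma$.

Derivatives of the flow grow at most exponentially, and area in the centre-unstable cone grows at least exponentially. This gives (M2), after passing to words of a fixed length if necessary.

If $\bar f$ has $m$ branches, at most $m^n$ letters have $n_a=n$. By Hölder's inequality,
$$\sum_{n_a=n}|I_a|^{1-\varepsilon_0}\le m^{n\varepsilon_0}(Ce^{-cn})^{1-\varepsilon_0}.$$
This gives (M3) for small $\varepsilon_0$. The other properties are contained in (F4). ∎

In any model, the map $F$ with inverse branches $h_a$ preserves an ergodic probability $\nu$ with a positive Hölder density $\nu'$. Put $g_w=|h_w'|\,\nu'\circ h_w/\nu'$. The functions $\log g_w$ are uniformly Hölder, and $\sum_ag_a=1$.

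Let $\mathbb P_x,\mathbb E_x$ refer to the Markov chain $(x_j)$ started at $x$ that chooses the letter $a$ with probability $g_a(x_{j-1})$. The transfer operator $\mathcal Lu(x)=\mathbb E_xu(x_1)$ satisfies the standard estimate
$$\Big\|\mathcal L^nu-\int u\,d\nu\Big\|_\infty\le Ce^{-cn}\|u\|_{C^\theta}\tag{2.1}$$
for each fixed $\theta\in(0,\eta]$. By (M2) and (M3),
$$\sum_a\|g_a\|_\infty e^{c\bar r_a}<\infty.\tag{2.2}$$
Define the roof function $R$ by $R\circ h_a=r_a$.

## 3. Differentiability at typical points

**Lemma 2.** *Given $\varepsilon>0$, there are $C,\rho>0$ and Lipschitz functions $\beta_1,\beta_2,\beta_3$ on $M$, with $\beta_1<0<\beta_2$ on $\Lambda$ and*
$$\int\beta_1\,d\mu<\chi^s+\varepsilon,\qquad\int\beta_2\,d\mu<\chi^u+\varepsilon,\qquad\int\beta_3\,d\mu<\varepsilon,$$
*with the following property. Let $p\in\Lambda$ and $e_i(t)=\exp\int_0^t\beta_i(p_s)\,ds$. If the orbits of $y,y'\in\Lambda$ stay $\rho$-close to that of $p$ during $[0,t]$, then*
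$$|y_t-y'_t|\le Ce_2(t)|y-y'|,\qquad\|D\varphi_t(y)\|\le Ce_2(t),\qquad\|(D\varphi_t|E^{cu}_y)^{-1}\|\le Ce_3(t).$$
*If also $y'\in W^{ss}_{\rm loc}(y)$, then $|y_t-y'_t|\le Ce_1(t)|y-y'|$.*

*Proof.* By the subadditive ergodic theorem, for large $T$ the functions
$$\tfrac1T\log\|D\varphi_T|E^s\|,\qquad\tfrac1T\log\|D\varphi_T\|,\qquad\tfrac1T\log\|(D\varphi_T|E^{cu})^{-1}\|$$
satisfy the three integral bounds and the sign conditions. Let the $\beta_i$ be slightly larger Lipschitz functions. For small $\rho$, each estimate then holds over one step of length $T$, with factor $e^{T\beta_i(p)}$.

Splitting $[0,t]$ at the times $s+jT$ gives the bound $C\exp\sum_jT\beta_i(p_{s+jT})$ for every $s\in[0,T)$. Take the geometric mean over $s$. ∎

Since $\chi^u+\alpha\chi^s<0$, we can fix these functions and $\kappa>0$ so that $\beta=\alpha\beta_1+\beta_2+\beta_3+\kappa$ has negative $\mu$-integral. Define
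$$K(p)=\sup_{t\ge0}\ \exp\int_0^t\beta(p_s)\,ds\in[1,\infty].$$
Then
$$e_1(t)^\alpha e_2(t)e_3(t)\le K(p)e^{-\kappa t}.\tag{3.1}$$
The function $K$ is finite at $\mu$-generic points. It changes by a bounded factor under bounded flow times, and across stable pairs of bounded size. We abbreviate $K(x)=K(\gamma(x))$.

**Lemma 3.** *(a) In every model, for each sufficiently small $\theta>0$,*
$$\mathbb E_xK(x_n)^\theta\le C+Ce^{-cn}K(x)^\theta,\qquad\int K^\theta d\nu<\infty.$$
*(b) There is a model with the following additional property.*

- **(M5)** *The arc $\gamma$ lies in the unstable manifold of a periodic orbit in $\Lambda$. There is a letter $0$ such that $r_0$ is constant and $K(h_0^kx)\le CK(x)$ for all $k$ and $x$.*

*Proof.* (a) Put
$$b_w(x)=\lim_{t\to\infty}\Big[\int_0^{t+r_w(x)}\beta(\varphi_s\gamma(h_wx))\,ds-\int_0^t\beta(\varphi_s\gamma(x))\,ds\Big].$$
These functions are continuous, $|b_a|\le C\bar r_a$, and $b_w(x)=\sum_jb_{a_j}(x_{j-1})$. Moreover $b_w(x)$ differs from $\int_0^{r_w(x)}\beta(\varphi_s\gamma(h_wx))\,ds$ by a bounded amount. Hence
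$$K(h_wx)\le e^{Cr_w(x)}+C_0e^{b_w(x)}K(x).\tag{3.2}$$

By (M4) and the ergodic theorem, the function $h_ax\mapsto b_a(x)$ has $\nu$-mean $\int R\,d\nu\int\beta\,d\mu<0$. By (2.1), $n^{-1}\mathbb E_xb_w(x)$ converges uniformly to this mean as $n=|w|\to\infty$.

Fix $n$ with $\mathbb E_xb_w(x)\le-\log C_0-1$ for all $x$. By (2.2) and Taylor expansion in $\theta$, we have $\mathbb E_x(C_0e^{b_w(x)})^\theta\le1-\theta/2$ for small $\theta$. So (3.2) gives
$$\mathbb E_xK(x_n)^\theta\le C+(1-\theta/2)K(x)^\theta,$$
and iteration proves the first estimate. For the second, apply the stationarity of $\nu$ to $\min(K^\theta,T)$, let $n\to\infty$, and then let $T\to\infty$.

(b) Since $|h_a'|\le\frac12$, dominated convergence shows that the mean oscillation of $b_w$ over words of length $n$ is $o(n)$. By the ergodic theorem there is therefore a word $w$ with $\sup b_w<0$ and $h_w(I)\subset\operatorname{int}I$. For this word, $K(h_w^kx)\le CK(x)$ for all $k$.

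The return map along $w$ has a hyperbolic fixed point, whose unstable curve crosses all the leaves over $I$. Slide that curve along the flow onto the strong unstable manifold of the fixed point. Take the result, parametrised by the leaf coordinate, as the new $\gamma$. It is $C^{1+\eta}$ by (F2).

This changes $R$ by a Hölder coboundary and $K$ by a bounded factor, and it makes $r_w$ constant. Finally, pass to words of length $k|w|$ with $k$ large, and call $w^k$ the letter $0$. ∎

From now on (M5) holds. In particular, $\gamma$ lies in $\Lambda$ and is tangent to $E^{cu}$.

For $q\in\Lambda$, let $\Pi_q$ be the projection onto $E^{cu}_q$ with kernel $E^s_q\oplus(T_qM)^\perp$. These projections commute with $D\varphi_t$.

**Lemma 4.** *Let $(p,q)$ be a stable pair of bounded size in $\Lambda$, with $K(p)<\infty$. Then the limit*
$$H_{pq}=\lim_{t\to\infty}H_t,\qquad H_t=(D\varphi_t|E^{cu}_q)^{-1}\Pi_{q_t}D\varphi_t(p),$$
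*exists and satisfies*
$$H_{pq}X(p)=X(q),\qquad D\varphi_tH_{pq}=H_{p_tq_t}D\varphi_t,\qquad\|(H_{pq}-\Pi_q)|T_pM\|\le CK(p)|p-q|^\alpha.$$
*If $(p',q')$ is another stable pair of bounded size in $\Lambda$ and $\delta=|p'-p|+|q'-q|$, then*
$$|\Pi_q(q'-q)-H_{pq}(p'-p)|\le CK(p)\delta^{1+\eta}.\tag{3.3}$$

*Proof.* After flowing for a bounded time, we may assume that the two points of each pair stay much closer to each other than $\rho$. For $0\le s\le1$,
$$H_{t+s}-H_t=(D\varphi_{t+s}|E^{cu}_q)^{-1}\Pi_{q_{t+s}}\big(D\varphi_s(p_t)-D\varphi_s(q_t)\big)D\varphi_t(p).$$
By Lemma 2 and (3.1), this has norm at most $CK(p)|p-q|^\alpha e^{-\kappa t}$. This gives convergence, equivariance and the norm bound. Also $|H_tX(p)-X(q)|\le Ce_3(t)e_1(t)\to0$.

For (3.3) we may assume that $\delta$ is small. Fix $\rho'\ll\rho$ and let $n$ be the largest integer with $\delta e_2(n)\le\rho'$. Then $n\ge c\log(1/\delta)$, and all four orbits stay $\rho$-close up to time $n$.

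Put $u_j=p'_j-p_j$, $v_j=q'_j-q_j$ and $D_j=v_j-u_j$. For $j\le n$,
$$|u_j|+|v_j|\le C\delta e_2(j),\qquad|D_j|\le C\min\{e_1(j),\delta e_2(j)\}.$$
Write $\varphi=\varphi_1$ and decompose
$$D_{j+1}=\big[\varphi(q_j+v_j)-\varphi(q_j+u_j)\big]+\big[\varphi(q_j+u_j)-\varphi(q_j)-\varphi(p_j+u_j)+\varphi(p_j)\big].$$
The first bracket is $D\varphi(q_j)D_j+O((\delta e_2(j))^\alpha|D_j|)$. The second is $O(e_1(j)^\alpha\delta e_2(j))$. Since $|D_j|\le Ce_1(j)^\alpha(\delta e_2(j))^{1-\alpha}$, we obtain
$$D_{j+1}=D\varphi(q_j)D_j+O\big(\delta e_1(j)^\alpha e_2(j)\big).$$

Therefore $Z_j=(D\varphi_j|E^{cu}_q)^{-1}\Pi_{q_j}D_j$ satisfies $|Z_{j+1}-Z_j|\le CK(p)\delta e^{-\kappa j}$. Since $\delta e_2(n)\ge c$, we also have
$$|Z_n|\le Ce_3(n)e_1(n)\le CK(p)\delta e^{-\kappa n}.$$
Hence $|Z_k|\le CK(p)\delta e^{-\kappa k}$ for all $k\le n$. On the other hand, Taylor's formula gives
$$Z_k=\Pi_qv_0-H_ku_0+O(e^{Ck}\delta^{1+\alpha}).$$
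Take $k=\lfloor c'\log(1/\delta)\rfloor$ with $c'$ small to obtain (3.3). ∎

For a function $r$ differentiable at $x$, put
$$Q(r,x)=|r'(x)|+\sup_{y\ne x}\frac{|r(y)-r(x)-r'(x)(y-x)|}{|y-x|^{1+\eta}}.$$

**Lemma 5.** *Let $(h,r)$ be a local branch and suppose $K(x)<\infty$. Then $r$ is differentiable at $x$. With $p=\gamma(x)$ and $q=\varphi_{r(x)}\gamma(hx)$,*
$$H_{pq}\gamma'(x)=h'(x)\,D\varphi_{r(x)}\gamma'(hx)+r'(x)X(q).\tag{3.4}$$
*For the letters of a model, $Q(r_a,x)\le(e^{\bar r_a}K(x))^C$. In particular, $r_a'$ is uniformly continuous on each set $\{K\le T\}$.*

*Proof.* Apply (3.3) with $p'=\gamma(y)$ and $q'=\varphi_{r(y)}\gamma(hy)$. Put $\Delta x=y-x$, $\Delta r=r(y)-r(x)$ and $d=|\Delta x|+|\Delta r|$. Taylor expansion of $p'$ and $q'$ gives
$$X(q)\Delta r=Z\Delta x+O(Sd^{1+\eta}),\qquad Z=H_{pq}\gamma'(x)-h'(x)D\varphi_{r(x)}\gamma'(hx).$$
Here $S\ge2$ is independent of $y$, and can be chosen so that also $|Z|\le S$, $|X(q)|\ge1/S$ and $d\le S|\Delta x|^\eta$. For a letter we may take $S=(e^{\bar r_a}K(x))^C$.

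If $|\Delta x|\le S^{-C'}$ with $C'$ large, the error term can be absorbed, and we get $d\le S^C|\Delta x|$. Thus
$$X(q)\Delta r=Z\Delta x+O(S^C|\Delta x|^{1+\eta}).$$
For larger $|\Delta x|$ this estimate is trivial after increasing $C$. It implies differentiability, (3.4), and the bound on $Q$. Comparing the expansions at two points of $\{K\le T\}$ gives the last assertion. ∎

## 4. The equilibrium forces a nonzero slope

The union of the weak stable leaves that meet an open transverse arc is open. So, by transitivity, any two such arcs in $\Lambda$ meet a common leaf. By (N), every such arc meets both $W^s(\sigma)$ and $W^{cs}(z)$.

At a regular point of $\Lambda$, let $\mathbf u=X/|X|$. Let $\mathbf n\in E^{cu}$ be a unit vector orthogonal to $\mathbf u$, chosen continuously along orbits. Write a vector of $E^{cu}$ transverse to $X$ as
$$e\,(|X|\mathbf n+\zeta X),$$
and call $\zeta$ its *slope*. The variational equation $\dot v=DX\,v$ gives
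$$\dot e=Ae,\qquad\frac d{dt}(e\zeta)=Be,\tag{4.1}$$
with the bounded coefficients
$$A=\langle DX\mathbf n,\mathbf n\rangle-\langle DX\mathbf u,\mathbf u\rangle,\qquad B=\langle DX\mathbf n,\mathbf u\rangle+\langle DX\mathbf u,\mathbf n\rangle.$$
Put
$$E_t(p)=\exp\int_0^tA(p_s)\,ds=\frac{|\det(D\varphi_t|E^{cu}_p)|}{|D\varphi_t\mathbf u(p)|^2}.\tag{4.2}$$
Since $|X|$ is bounded above, and bounded below on $\gamma$, area expansion gives $E_t(\gamma(y))\ge ce^{ct}$.

**Lemma 6 (growth).** *For every $\varepsilon>0$ there is $C$ with the following property. Every sufficiently short interval $J\subset I$, of length $\delta$, contains a set of positive measure of points $y$ for which there is a time $\tau\ge C^{-1}\log(1/\delta)$ with*
$$K(\varphi_\tau\gamma(y))\le C,\qquad E_t(\gamma(y))\le C\delta^{-1}e^{\varepsilon t}\quad(0\le t\le\tau).$$

*Proof.* We may assume that $\varepsilon$ is small, and it suffices to obtain the bound with $4\varepsilon$ in place of $\varepsilon$.

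A *transversal* is an arc in $\Lambda$ tangent to $\mathbf n$. Its *scaled length* is $\ell=\int|dp|/|X(p)|$. Along a transversal,
$$\frac{d\mathbf u}{d\ell}=DX\mathbf n-\langle DX\mathbf n,\mathbf u\rangle\mathbf u.\tag{4.3}$$
The position, $\mathbf u$ and $\log|X|$ all vary by $O(\ell)$. Hence the oscillation of $A$ along a transversal tends to zero with $\ell$, uniformly.

*Sliding.* Let $e(y,t)>0$ and $\zeta(y,t)$ be the coordinates of $D\varphi_t\gamma'(y)$. The arc $y\mapsto\varphi_{T(y)}\gamma(y)$ is a transversal exactly when $T'=-(e\zeta)(y,T)$. Its scaled length is then $\int e(y,T(y))\,dy$.

Let $T_s$ be the solutions obtained by increasing the value of $T$ at one point by $s$, and let $\ell(s)$ be their scaled lengths. By (4.1),
$$\partial_sT_s=\exp\Big(-\int Be\,dy\Big)=1+O(\ell(s)).$$
So the family continues as long as $\ell(s)$ is small. Choose $\ell_0$ so small that, while $\ell(s)\le\ell_0$, we have $\frac12\le\partial_sT_s\le2$ and the function $\partial_s\log e(y,T_s(y))=A\,\partial_sT_s$ oscillates by at most $\varepsilon$ in $y$. Then
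$$\frac{e(y,T_s(y))}{e(y,T_0(y))}\le e^{\varepsilon s}\frac{\ell(s)}{\ell(0)}.\tag{4.4}$$

*Cutting.* Consider a transversal of scaled length $\ell_0$ that comes within a small distance $\rho$ of an equilibrium. Let $\xi$ be a linear form whose restriction to $E^{cu}$ at the equilibrium is a unit left eigenvector of $DX$ for $\lambda_u$.

Wherever $|\xi(\mathbf u)|$ is small, $|\xi(\mathbf n)|$ is close to $1$, and (4.3) gives $|d\xi(\mathbf u)/d\ell|\ge\lambda_u/2$. As $\ell_0$ is small, there is therefore a subarc of scaled length $\ell_0/4$ on which $|\xi(\mathbf u)|\ge c\ell_0$.

For the linearised flow at the equilibrium and such a direction $\mathbf u$, the quotient in (4.2) is at most
$$e^{(\lambda_s-\lambda_u)t}(c\ell_0)^{-2}\le(c\ell_0)^{-2}.$$
Put $C_1=2(c\ell_0)^{-2}$ and $\ell_1=\ell_0/(4C_1)$, and choose $t_*$ with $\ell_0/\ell_1\le e^{\varepsilon t_*/2}$. By continuity we can now fix $\rho$ so small that $E_t\le C_1$ on the subarc for $0\le t\le t_*$.

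To *cut* is to keep only a piece of this subarc of scaled length $\ell_1$. That piece must slide for time at least $t_*/2$ before its scaled length reaches $\ell_0$.

*The procedure.* Start with a transversal over $J$ with $T=O(\delta)$, and slide it until $\ell=\ell_0$. If it then avoids the $\rho$-neighbourhood of the equilibria, stop. Otherwise cut and repeat.

After $k$ cuts, the total sliding time satisfies $s\ge(k-1)t_*/2$. By (4.4), every surviving $y$ satisfies, at its current flow time $t$,
$$E_t(\gamma(y))\le C\delta^{-1}e^{\varepsilon s}(\ell_0/\ell_1)^k\le C\delta^{-1}e^{2\varepsilon s}\le C\delta^{-1}e^{4\varepsilon t}.$$
Since $E_t\ge ce^{ct}$ and $\varepsilon$ is small, the procedure stops. The first slide alone takes time at least $C^{-1}\log(1/\delta)$.

*The final arc.* The transversals of scaled length $\ell_0$ that avoid the open $\rho$-neighbourhood of the equilibria form a compact family. Each has an interior subarc related to a subarc of $\gamma$ by weak stable holonomy. By (F2) and (M4), $K$ is bounded on a subset of that subarc of positive measure.

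Short holonomies carry this subset to all nearby transversals, and change $K$ by a bounded factor. By compactness there is one constant $C$ such that $\{K\le C\}$ has positive measure on every member of the family. ∎

**Proposition 7.** *There is a local branch $(h,r)$ with $r'\ne0$ on a set of positive measure.*

*Proof.* Choose interior points $x_*,y_*\in I$ with $\gamma(x_*)\in W^s(\sigma)$ and $\gamma(y_*)\in W^{cs}(z)$. After moving $z$ along its orbit, $(\gamma(y_*),z)$ is a stable pair.

*Step 1: passage near $\sigma$ creates large slopes.* The arc $\gamma$ is transverse to $W^s(\sigma)$. For $x$ on one side of $x_*$, the orbit of $\gamma(x)$ passes near $\sigma$ and then hits a small cross-section through $z$, at a time $T(x)$. Before that time it spends only a bounded time outside any given neighbourhood of $\sigma$.

Near $\sigma$, the distance to $W^s_{\rm loc}(\sigma)$ and the vectors in the unstable cone grow at rates close to $\lambda_u$. Area in $E^{cu}$ grows at a rate close to $\lambda_u+\lambda_s$. Thus, as $x\to x_*$,
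$$|x-x_*|=e^{-(\lambda_u+o(1))T},\quad|D\varphi_T\gamma'(x)|=e^{(\lambda_u+o(1))T},\quad|\det D\varphi_T|E^{cu}|=e^{(\lambda_u+\lambda_s+o(1))T}.$$
Put $\lambda=|\lambda_s|/\lambda_u\in(0,1)$. The component of $D\varphi_T\gamma'(x)$ normal to $X$ has size $|x-x_*|^{\lambda-1+o(1)}$. Its slope therefore has modulus $|x-x_*|^{-\lambda+o(1)}$.

The hitting points form an arc that is tangent to $E^{cu}$ and ends at $z$. Weak stable holonomy carries this arc onto a one-sided neighbourhood of $y_*$. Write $y=P(x)$ for the resulting map. By (F2),
$$|y-y_*|=|x-x_*|^{\lambda+o(1)}.$$
Let $h=P^{-1}$, and let $r$ be $T\circ h$ plus the bounded time lag of the holonomy. This is a local branch on every compact subinterval of the one-sided neighbourhood, of size bounded independently of the subinterval. Moreover,
$$\big|\text{slope of }D\varphi_{r(y)}\gamma'(hy)\big|=|y-y_*|^{-1+o(1)}.\tag{4.5}$$

*Step 2: the linear holonomy creates smaller slopes.* Let $p=\gamma(y)$ and $q=\varphi_{r(y)}\gamma(hy)$. Mark quantities along the orbit of $q$ with a tilde.

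Since $X\in E^{cu}$, domination gives $|p_t-q_t|\le Ce^{-ct}|X(p_t)|$. With compatible orientations, it follows that $\mathbf u$, $\mathbf n$, $\log|X|$, $A$ and $B$ differ at $p_t$ and $q_t$ by $O(e^{-c_1t})$, for some $c_1>0$. Hence
$$G_t:=\exp\int_t^\infty(A-\tilde A)\,ds=1+O(e^{-c_1t}),\qquad E_tG_t=\tilde E_tG_0.$$

Apply Lemma 6, with $\varepsilon=c_1/4$, to the interval $\delta\le|y-y_*|\le2\delta$ in the domain of $h$. Take $y$ and $\tau$ as given by that lemma. Let $\zeta_t$ and $\tilde\zeta_t$ be the slopes of $D\varphi_t\gamma'(y)$ and $D\varphi_tH_{pq}\gamma'(y)$.

By Lemma 4, the map $H_{p_\tau q_\tau}$ sends $X(p_\tau)$ to $X(q_\tau)$, and sends $\mathbf n$ to $\tilde{\mathbf n}+O(e^{-c_1\tau})$. Here $c_1$ is chosen at the outset so that also $|p_t-q_t|^\alpha\le Ce^{-c_1t}$. For small $\delta$ the slope $\tilde\zeta_t$ is therefore defined, and
$$|\zeta_\tau-G_\tau\tilde\zeta_\tau|\le Ce^{-c_1\tau}(1+|\zeta_\tau|).$$
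By (4.1),
$$\frac d{dt}\big[E_t(\zeta_t-G_t\tilde\zeta_t)\big]=E_t(B-G_t\tilde B)=O(E_te^{-c_1t}),\qquad E_\tau|\zeta_\tau|\le C+C\int_0^\tau E_t\,dt.$$
Since $\zeta_0$ is bounded, integration gives
$$|\tilde\zeta_0|\le C+CE_\tau e^{-c_1\tau}+C\int_0^\tau E_te^{-c_1t}\,dt.$$
Interpolating between $E_t\le e^{Ct}$ and $E_t\le C\delta^{-1}e^{c_1t/4}$ gives $E_t\le C\delta^{\eta-1}e^{c_1t/2}$, for some $\eta>0$. Therefore
$$|\tilde\zeta_0|\le C\delta^{\eta-1}.$$

If $r'(y)=0$, then (3.4) shows that $\tilde\zeta_0$ is the slope in (4.5). This is impossible for small $\delta$. Thus $r'(y)\ne0$ on the set given by Lemma 6. ∎

**Corollary 8.** *There is a model satisfying (M5) and*

- **(M6)** *there is a letter $1$ with $r_1'\ne0$ on a set of positive measure.*

*Proof.* Suppose the present model fails (M6). Then $r_w'=0$ almost everywhere, for every word $w$.

Take $(h,r)$ from Proposition 7. Choose a long word $w$ such that $h_w(I)$ lies in the domain of $h$ and meets $\{r'\ne0\}$ in positive measure, and such that $I_*=hh_w(I)$ avoids the fixed point of $h_0$. The branch $(h\circ h_w,\ r\circ h_w+r_w)$ is defined on all of $I$ and has the property in (M6).

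Form a new model from this branch and the words whose cylinders $h_v(I)$ are maximal among cylinders disjoint from $\operatorname{int}I_*$. The parent of each such cylinder contains an endpoint of $I_*$, so there are at most four parents of each length. The new words therefore contribute at most
$$4\sum_{n\ge0}2^{-n(1-\varepsilon_0)}\sum_a\|h_a'\|_\infty^{1-\varepsilon_0}<\infty$$
to (M3). Properties (M1), (M2) and (M4) persist. A power of the letter $0$ is among the new letters, so (M5) persists as well. ∎

## 5. The slopes do not concentrate

Fix a model satisfying (M1)–(M6), and consider points $x$ with $K(x)<\infty$. For the random word $w$ of length $n$, write $s_n=r_w'(x)$ and $Q_n=Q(r_w,x)$. By Lemma 5 and bounded distortion,
$$Q_n\le C\sum_{j=1}^n2^{-j}\big(e^{\bar r_{a_j}}K(x_{j-1})\big)^{C_2}.$$
Fix a small $\theta>0$ and put $V=K^{C_2\theta}$. Lemma 3 and (2.2) show that $V\in L^1(\nu)$ and
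$$\mathbb E_xV(x_n)^k\le C+Ce^{-cn}V(x)^k,\qquad\mathbb E_xQ_n^{k\theta}\le CV(x)^k\qquad(k=1,2).\tag{5.1}$$

For $t\in\mathbb R$, put $t_n=(t-s_n)/h_w'(x)$. Then
$$t_{n}=\frac{t_{n-1}-r_{a_n}'(x_{n-1})}{h_{a_n}'(x_{n-1})},$$
so $(x_n,t_n)$ is a Markov chain.

**Lemma 9.** *For every $T$ there are $c_0,p_0>0$ and $N_0$ such that $\mathbb P_x(|t_N|\ge c_02^N)\ge p_0$ whenever $V(x)\le T$, $t\in\mathbb R$ and $N\ge N_0$.*

*Proof.* By (M6) there is a set $G$ with $\nu(G)>0$ on which $V$ is bounded and $|r_1'|\ge8d$, for some $d>0$. By (5.1) we can choose $T'\ge\sup_GV$ such that $\mathbb P_x(V(x_n)>T')\le\nu(G)/4$ for all $n$.

By Lemma 5, $G$ has a metric neighbourhood $G'$ such that $|r_1'|\ge4d$ on $G'\cap\{V\le T'\}$. By (2.1) there is $n$ with $\mathbb P_x(x_n\in G')\ge\nu(G)/2$ for all $x$. So, with probability at least $\nu(G)/4$, the point $y=x_n$ satisfies $V(y)\le T'$ and $|r_1'(y)|\ge4d$.

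From $y$, consider the two continuations $(0,0,\dots,0)$ and $(1,0,\dots,0)$ of length $k$. Their slopes at $y$ are $0$ and $r_1'(y)$. One of these is at distance at least $2d$ from $t_n$.

By (M5) and (3.2), both continuations end in a set $\{V\le T''\}$ with $T''$ independent of $k$. By (5.1) there is $S$, independent of $k$, such that a further random word of any prescribed length has slope of modulus at most $S$ with probability at least $\frac12$.

Fix $k$ with $2^{-k}S\le d$. Each of the two continuations has probability bounded below. So, with probability bounded below, the total slope accumulated from $y$ is at distance at least $d$ from $t_n$. In that case $|t_N|\ge2^{N-n}d$. ∎

**Proposition 10.** *For all $t\in\mathbb R$, $0<\delta<1$ and $n\ge\log(1/\delta)$,*
$$\mathbb P_x(|s_n-t|\le\delta)\le CV(x)\delta^c.$$

*Proof.* Let
$$W(x,t)=\min\{1+\varepsilon V(x),\ LV(x)^2|t|^{-\theta}\}.$$
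We choose $L\ge1$, then $N$, then $\varepsilon\in(0,1]$, so that
$$\mathbb E_xW(x_N,t_N)\le(1-c)W(x,t).\tag{5.2}$$

If $|s_N|\le|t|/2$, then $|t_N|\ge2^{N-1}|t|$. Otherwise $W(x_N,t_N)\le2V(x_N)(2|s_N|/|t|)^\theta$. By (5.1) and the Cauchy–Schwarz inequality,
$$\mathbb E_xW(x_N,t_N)\le C(L2^{-\theta N}+1)V(x)^2|t|^{-\theta},$$
with $C$ independent of $L,N,\varepsilon$. For large $L$ and $N$, this proves (5.2) whenever the second entry realises the minimum.

Now suppose $W(x,t)=1+\varepsilon V(x)$. For large $N$ we have $\mathbb E_xV(x_N)\le C_3+V(x)/4$, with $C_3$ independent of $N$. There are two cases.

- If $V(x)\ge4C_3$, then $\mathbb E_xW(x_N,t_N)\le1+\varepsilon V(x)/2\le(1-\varepsilon/4)W(x,t)$.
- If $V(x)<4C_3$, use Lemma 9 and Markov's inequality. With probability at least $p_0/2$, we have both $|t_N|\ge c_02^N$ and $V(x_N)\le4C_3/p_0$. For large $N$ this forces $W(x_N,t_N)\le\frac12$. Hence, for small $\varepsilon$,
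$$\mathbb E_xW(x_N,t_N)\le1+2\varepsilon C_3-p_0/4\le1-p_0/8.$$

This proves (5.2).

Let $m\le n$ be a multiple of $N$, and let $v$ be the word formed by the first $m$ letters. By (M3),
$$\mathbb P_x(|h_v'(x)|\le\delta)\le C^m\delta^{\varepsilon_0}.$$
If $|h_v'(x)|>\delta$ and $|s_n-t|\le\delta$, then the slope at $x_m$ of the remaining word is within $1$ of $t_m$. By (5.1), the conditional probability of this is at most
$$C\min\{1,V(x_m)|t_m|^{-\theta}\}\le CW(x_m,t_m).$$
By (5.2), therefore,
$$\mathbb P_x(|s_n-t|\le\delta)\le C^m\delta^{\varepsilon_0}+Ce^{-cm}V(x).$$
Take $m$ to be a small multiple of $\log(1/\delta)$. ∎

## 6. Proof of Theorem A

For complex $s$, put $b=\operatorname{Im}s$ and
$$\mathcal L_su=\sum_ag_a\,e^{-sr_a}\,u\circ h_a,\qquad\|u\|_b=\|u\|_\infty+\frac{|u|_\theta}{1+|b|}.$$
Interpolation in (M2) gives $|r_a|_\theta\le C\bar r_ae^{C\theta\bar r_a}$. We take $\theta$ small enough for (2.2) to absorb this growth. Then $s\mapsto\mathcal L_s$ is a holomorphic family of operators on $C^\theta(I)$ in a strip $|\operatorname{Re}s|\le\varepsilon_1$.

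Estimating one step directly and iterating gives
$$\|\mathcal L_s^nu\|_\infty\le e^{Cn|\operatorname{Re}s|}\|u\|_\infty,\qquad|\mathcal L_s^nu|_\theta\le e^{Cn|\operatorname{Re}s|}\big(C(1+|b|)\|u\|_\infty+2^{-\theta n}|u|_\theta\big).\tag{6.1}$$

**Proposition 11.** *For large $|b|$ and all $n\ge C\log|b|$, we have $\|\mathcal L_{ib}^n\|_b\le|b|^{-c}$.*

*Proof.* Let $\|u\|_b\le1$. Take $n=\lceil C\log|b|\rceil$, with $C\ge1$ large enough that $2^{-\theta n}(1+|b|)\le1$. Then
$$\int|\mathcal L_{ib}^nu|^2d\nu=\sum_{|w|=|v|=n}\int_I\Phi_{wv}\,e^{-ib(r_w-r_v)}dx,\qquad\Phi_{wv}=\nu'g_wg_v\,(u\circ h_w)\,\overline{(u\circ h_v)},$$
and $\|\Phi_{wv}\|_{C^\theta}\le C\inf(g_wg_v)$.

Put $\ell=|b|^{-1/(1+\eta/2)}$. Then $|b|\ell$ is a positive power of $|b|$, and $|b|\ell^{1+\eta}$ is a negative power. Replace the integrand at $x$ by its average over $[x,x+\ell]$, freeze the amplitude at $x$, and linearise the phase at $x$. The sum is then at most
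$$C\ell^\theta+C\int\mathbb E_x\otimes\mathbb E_x\Big[\min\Big\{1,\frac1{|b|\ell\,|s_n-\tilde s_n|}\Big\}+\min\big\{1,|b|\ell^{1+\eta}(Q_n+\tilde Q_n)\big\}\Big]d\nu(x),$$
where tildes refer to an independent copy of the chain.

For the first term, condition on $\tilde s_n$ and apply Proposition 10 with $\delta=(|b|\ell)^{-1/2}$. For the second, use $\min\{1,y\}\le y^\theta$ and (5.1). Since $V\in L^1(\nu)$, we obtain
$$\|\mathcal L_{ib}^nu\|_{L^2(\nu)}\le C|b|^{-c}.$$

By (2.1) and (6.1),
$$\|\mathcal L_{ib}^{n+m}u\|_\infty\le\big\|\mathcal L^m|\mathcal L_{ib}^nu|\big\|_\infty\le C|b|^{-c}+Ce^{-cm}|b|.$$
Take $m$ to be a large multiple of $\log|b|$, and apply (6.1) for at least $m$ further steps. ∎

### The resolvent

Fix a large $|b|$ and $n=\lceil2C\log|b|\rceil$. On the rectangle $|\operatorname{Re}s|\le\varepsilon_1$, $|\operatorname{Im}s-b|\le1$, the function $\log\|\mathcal L_s^n\|_b$ is subharmonic. It is at most $C\log|b|$ everywhere, and at most $-c\log|b|$ on the imaginary axis.

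Apply the two-constants theorem in each half of the rectangle. It gives $\varepsilon_2>0$, independent of $b$, such that $\|\mathcal L_s^n\|_b\le\frac12$ when $\operatorname{Im}s=b$ and $|\operatorname{Re}s|\le\varepsilon_2$. Hence
$$\|(1-\mathcal L_s)^{-1}\|_{C^\theta}\le|b|^C\qquad(|\operatorname{Re}s|\le\varepsilon_2,\ |b|\text{ large}).\tag{6.2}$$

By (6.1), each $\mathcal L_{ib}$ has essential spectral radius less than $1$. Suppose $\mathcal L_{ib}u=u$ with $b\ne0$ and $u\ne0$. The operator $\mathcal L_{ib}$ is the $L^2(\nu)$-adjoint of the isometry $u\mapsto e^{ibR}u\circ F$, so $u=e^{ibR}u\circ F$. Then $\mathcal L_{ikb}u^k=u^k$ for all $k\ge1$, contradicting Proposition 11.

After decreasing $\varepsilon_2$, analytic Fredholm theory shows that $(1-\mathcal L_s)^{-1}$ is holomorphic on $|\operatorname{Re}s|\le\varepsilon_2$, except for a pole at $0$.

### The semiflow

We use the Laplace transform method of [P, D]. Let $F_t$ be the suspension semiflow over $F$ with roof $R$, and let $m$ be the normalisation of $\nu\times{\rm Leb}$. Put $\pi(x,\tau)=\varphi_\tau\gamma(x)$ for $0\le\tau<R(x)$.

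Let $\|u\|_{C^1(M)}\le1$. Let $v$ be a function on the suspension with $\|v\|_\infty\le1$ and mean zero. Set
$$\Gamma(t)=\int u\circ\pi\cdot v\circ F_t\,dm,$$
$$u_s(x)=\int_0^{R(x)}e^{s\tau}u(\pi(x,\tau))\,d\tau,\qquad v_s(x)=\int_0^{R(x)}e^{-s\tau}v(x,\tau)\,d\tau.$$
Splitting according to the number of returns gives, for small $\operatorname{Re}s>0$,
$$\hat\Gamma(s)=\hat\Gamma_0(s)+\frac1{\int R\,d\nu}\int(1-\mathcal L_s)^{-1}(\mathcal L_su_s)\cdot v_s\,d\nu.$$
Here $\Gamma_0$ is the contribution of orbit segments with no return. It decays exponentially by (2.2).

For $0\le\tau\le\bar r_a$, interpolation gives $|u\circ\varphi_\tau\circ\gamma\circ h_a|_\theta\le Ce^{C\theta\bar r_a}$. So, in a narrow strip about the imaginary axis, $\mathcal L_su_s$ is holomorphic in $C^\theta$ with norm $O(1+|b|)$. In the same strip, $v_s$ is holomorphic and bounded in $L^1(\nu)$.

Thus $\hat\Gamma$ extends meromorphically to a strip, with polynomial growth by (6.2). By ergodicity $\Gamma$ has Cesàro limit $0$, so $s\hat\Gamma(s)\to0$ as $s\downarrow0$. The singularity at $0$ is therefore removable.

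Shifting the variable $\tau$ in the definition of $\Gamma$ shows that $\Gamma$ is uniformly Lipschitz. Convolve $\Gamma$ with a smooth mollifier of width $\delta$, and move the contour of Laplace inversion into the left half of the strip. This gives
$$|\Gamma(t)|\le C\delta+C\delta^{-C}e^{-ct}\qquad(t\ge1).$$
Optimising $\delta$ yields
$$|\Gamma(t)|\le Ce^{-ct}.\tag{6.3}$$

### The flow

For every point $\omega$ of the suspension and every $t\ge0$, the points $\pi F_t\omega$ and $\varphi_t\pi\omega$ form a stable pair of bounded size.

Let $\Psi$ be continuous and uniformly Lipschitz along local strong stable leaves. By invariance of $m$, the integrals $\int\Psi\circ\varphi_{T+t}\circ\pi\,dm$ vary by $O(e^{-cT})$ over $t\ge0$. By (M4), their Cesàro limit is $\int\Psi\,d\mu$. Hence
$$\int\Psi\,d\mu=\int\Psi\circ\varphi_T\circ\pi\,dm+O(e^{-cT}).$$

Let $u,v$ have $C^1$ norm at most $1$. Apply this estimate to $u$, $v$ and $u\cdot v\circ\varphi_t$. The stable Lipschitz constant of the last function is bounded independently of $t$.

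It follows that the correlation in (1.1) equals the $F_t$-correlation of $u\circ\varphi_T\circ\pi$ and $v\circ\varphi_T\circ\pi$, up to $O(e^{-cT})$. By (6.3), that correlation is $O(e^{CT}e^{-ct})$. Taking $T$ to be a small multiple of $t$ proves Theorem A. ∎

## 7. Proofs of Theorem B and Corollary D

**Proof of Theorem B(1).** By Theorem A with $\alpha=1$, it suffices to show that $\chi^u<|\chi^s|$.

By [APPV], $\mu$ is an SRB measure with support $\Lambda$, and its entropy is $\chi^u$. Ruelle's inequality for $\varphi_{-1}$ gives $\chi^u\le|\chi^s|$.

Suppose equality holds. Then $\varphi_{-1}$ satisfies the entropy formula. By Ledrappier and Young [LY], the conditional measures of $\mu$ on stable manifolds have positive densities. So $W^{ss}_{\rm loc}(p)\subset\Lambda$ for almost every $p$, and by continuity for every $p\in\Lambda$.

In particular $W^{ss}_{\rm loc}(\sigma)\subset\Lambda$. At a regular point of this invariant curve, $X$ lies in both $E^s$ and $E^{cu}$, which is impossible. ∎

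Corollary D now follows from Theorems A and C. Indeed, singular hyperbolicity is $C^1$-open, and a time change preserves transitivity, the weak stable leaves and the ratio $\chi^u/|\chi^s|$. The physical measure of $X_\psi$ is $\mu_\psi$.

For part (2), call a regular point $p\in\Lambda$ *exceptional* if the closure of $W^{cs}(p)$ does not contain $\Lambda$.

**Lemma 12.** *In any singular hyperbolic attractor, an exceptional point lies on the stable manifold of a periodic orbit or on an orbit connecting equilibria.*

*Proof.* Let $p$ be exceptional. The complement of $\overline{W^{cs}(p)}$ is open, is saturated by weak stable leaves, and meets $\Lambda$. It defines an open set $Y$ in the domain of $\bar f$, with $\bar f(Y)\subset Y$.

Only finitely many components of $Y$ contain a discontinuity of $\bar f$. Let $\ell>0$ be smaller than the lengths of all the pieces into which the discontinuities cut these components. Let $Y'$ be the union of the finitely many components of $Y$ of length at least $\ell$. Since $|\bar f'|\ge2$, we have $\bar f(Y')\subset Y'$, and every $\bar f$-orbit in $Y$ enters $Y'$. Using one-sided limits at discontinuities, it then stays in $\overline{Y'}$. This applies to the iterates along a dense orbit of $\Lambda$.

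Suppose the orbit of $p$ does not connect equilibria. By (F3), it meets the interior of $\Sigma$ at an unbounded set of times. The dense orbit shadows each compact piece of it arbitrarily closely and arbitrarily late. Within time $T_1+1$ of each shadowed crossing, the dense orbit has a Poincaré iterate.

Passing to limits, the orbit of $p$ meets leaves in $\overline{Y'}$ at an unbounded set of times. These leaves are not in $Y$, so they lie in the finite set $\partial Y'$. The orbit therefore meets one local leaf at two distant times. Hence $(p,p_T)$ is a stable pair for some $T>0$.

The sequence $p_{kT}$ then converges to a fixed point of $\varphi_T$ on the strong stable manifold of $p$. This point is not an equilibrium, because $X(p)\notin E^s$. So it is periodic. ∎

**Proof of Theorem B(2).** We show that (N) is dense and open in $\mathcal U$.

*Density.* Kupka–Smale vector fields are $C^k$-dense. For such a field, no unstable separatrix in $\Lambda$ lies in the stable manifold of an equilibrium or periodic orbit, since that intersection would not be transverse.

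Let $\sigma\in\Lambda$ be an equilibrium. By transitivity, $W^s(\sigma)\cap\Lambda$ contains a regular point. By Lemma 12, neither this point nor any regular point of $W^u(\sigma)$ is exceptional. So (N) holds.

*Openness.* Suppose (N) holds, and let $\mathcal O$ be the periodic orbit in (M5). Then $W^u(\mathcal O)$ crosses $W^s(\sigma)$ and $W^{cs}(z)$. The other branches of the model give $\mathcal O$ a transverse homoclinic orbit. Compact pieces of all these manifolds vary continuously with the vector field, so the crossings persist under $C^1$-small perturbations in $\mathcal U$.

For the perturbed field, Lemma 12 shows that a horseshoe associated with $\mathcal O$ contains non-exceptional points. Their leaves lie in $\overline{W^s(\mathcal O)}$, so this closure contains $\Lambda$. Any weak stable leaf meeting $W^u(\mathcal O)$ accumulates on $\mathcal O$. Its closure therefore contains $W^s(\mathcal O)$, and hence $\Lambda$. Thus (N) persists. ∎

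## 8. Proof of Theorem C

Let $Z_k$ be the set of $\psi$ for which $(X_\psi,\mu_\psi)$ satisfies (1.1) with $C=k$ and $c=1/k$. It is relatively closed. By Baire's theorem, it suffices to show that it has empty interior.

Suppose not. The interior then contains a function in $C^2_c(O)$. Making that time change first, which preserves the ratio of the exponents, we may assume that $0$ is an interior point of $Z_k$. Fix $\alpha'$ with
$$\alpha<\alpha'<\min\{\chi^u/|\chi^s|,\ |\chi^s|/\chi^u\}.$$
We construct arbitrarily small time changes that have an approximate eigenfunction.

### Step 1: the invariant one-form

Call a function $S\ge1$ *tempered* if $\log S(p_t)=o(|t|)$ almost everywhere. Let $E^s\oplus\mathbb RX\oplus E^u$ be the Oseledets splitting. Let $\omega$ be the measurable invariant one-form with $\omega(X)=1$ that vanishes on $E^s\oplus E^u$ and on the normal bundle of $M$.

For every $\varepsilon>0$ there is a tempered function $S$ that bounds the projections of the splitting and such that, for $t\ge0$ and all $p'\in M$,
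$$\|D\varphi_t|E^s_p\|\le S(p)e^{(\chi^s+\varepsilon)t},\qquad\|D\varphi_{-t}|E^u_p\|\le S(p)e^{(-\chi^u+\varepsilon)t},\qquad\|\omega_{p_{\pm t}}\|\le S(p)e^{\varepsilon t},$$
$$|p_t-p'_t|\le S(p)e^{(\chi^u+\varepsilon)t}|p-p'|,\qquad|p_{-t}-p'_{-t}|\le S(p)e^{(|\chi^s|+\varepsilon)t}|p-p'|.$$
The first line is a standard consequence of Oseledets' theorem. For the second, apply the construction of $\beta_2$ in Lemma 2, which uses no hyperbolicity, to $X$ and to $-X$, and use Birkhoff's theorem. This gives the bounds until the right-hand sides reach $\rho$. After that they are trivial, up to a constant.

Let $v\in E^u_p$ be a unit vector. By invariance of $\omega$ and telescoping,
$$\omega_{p'}(v)=\sum_{j\ge0}\omega_{p'_{-j-1}}\Big(\big[D\varphi_{-1}(p'_{-j})-D\varphi_{-1}(p_{-j})\big]D\varphi_{-j}(p)v\Big).$$
The $j$-th term is at most
$$CS(p')S(p)^2|p-p'|^{\alpha'}e^{(\alpha'|\chi^s|-\chi^u+3\varepsilon)j},$$
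which is summable for small $\varepsilon$. The same argument in forward time treats $v\in E^s_p$. Also $|\omega_{p'}(X(p))-1|\le CS(p')|p-p'|$. So, with a new tempered function $S$,
$$\|(\omega_p-\omega_{p'})|T_pM\|\le S(p)S(p')|p-p'|^{\alpha'}.\tag{8.1}$$

### Step 2: a cross-section

Take a small transverse disc through a regular point of $O\cap\operatorname{supp}\mu$, with an embedded flow box of half-length $t_0$ inside $O$. Give it coordinates in $\mathbb R^2$, and let $\mu_\Sigma$ be the induced measure. By Fubini's theorem there is a smaller concentric disc $\Sigma$ such that $\log\operatorname{dist}(\cdot,\partial\Sigma)$ is $\mu_\Sigma$-integrable.

Let $f$ and $\tau$ be the first return map and return time of $\Sigma$. Since $\tau$ is integrable, $e^{C\tau}$ is tempered along $f$-orbits. The inverse distance to $\partial\Sigma$ at crossings of the larger disc is tempered as well.

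We can therefore enlarge $S$ on $\Sigma$, keeping $\log S(f^jy)=o(j)$, so that $f$ and $\tau$ are $C^2$, with norms at most $S(y)$, on a ball $B(y,1/S(y))\subset\Sigma$. We may also assume that (8.1) holds for $\omega|T\Sigma$ in coordinates. Invariance of $\omega$ gives
$$f^*\omega=\omega+d\tau\quad\text{almost everywhere on }\Sigma.\tag{8.2}$$

### Step 3: the time change

Fix a small $\varepsilon>0$ and let $\delta\to0$. Take a *coarse* square grid of mesh $\delta$ and a *fine* square grid of mesh $\delta^{1+3\varepsilon}$. Call a typical point $y\in\Sigma$ *good* if

- $S(y)\le\delta^{-\varepsilon}$;
- $y$ is at distance at least $\delta^{1+\varepsilon}$ from the coarse grid lines;
- $y$ is at distance at least $\delta^{1+4\varepsilon}$ from the fine grid lines.

By averaging over translations, we can position the grids so that the last two conditions exclude measure $O(\delta^\varepsilon)$. Since $S$ is tempered, for every fixed $L$,
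$$\mu_\Sigma\{y\in\Sigma:\ f^jy\text{ is not good for some }0\le j\le L\log(1/\delta)\}\to0.\tag{8.3}$$

For each coarse square $Q$, let $\omega_Q$ be the value of $\omega|T\Sigma$ at a good point of $Q$, or $0$ if there is none. Regard $\omega_Q$ as a linear function on $\mathbb R^2$, and put
$$\Theta(y)=\omega_Q(y)\quad(y\in Q),\qquad D=\tau+\Theta-\Theta\circ f.$$

Let $q$ be a fine square containing a point $y_q$ such that $y_q$ and $fy_q$ are both good. The set $f(q)$ has diameter $O(\delta^{1+2\varepsilon})$. Hence $q$ and $f(q)$ lie in single coarse squares $Q$ and $Q'$. By (8.2) and (8.1),
$$dD(y_q)=(\omega_Q-\omega_{y_q})-(\omega_{Q'}-\omega_{fy_q})\circ Df(y_q)=O(\delta^{\alpha'-3\varepsilon}).$$
The second derivatives of $D$ on $q$ are $O(\delta^{-2\varepsilon})$. So $D$ oscillates by $O(\delta^{1+\alpha'})$ on $q$.

Put $b=\delta^{-1-\alpha'+\varepsilon}$. Choose $\kappa_q\in[0,2\pi/b)$ with $b(D(y_q)+\kappa_q)\in2\pi\mathbb Z$. Let $\kappa$ be the sum, over these squares $q$, of smooth bumps supported in $q$ and equal to $\kappa_q$ at distance at least $\delta^{1+4\varepsilon}$ from $\partial q$. For small $\varepsilon$,
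$$\|\kappa\|_{C^{1+\alpha}}\le Cb^{-1}\delta^{-(1+4\varepsilon)(1+\alpha)}\to0.$$

Fix a smooth function $\chi$ supported in $(0,t_0)$, with integral $1$. Define $\psi(\varphi_ty)=\chi(t)\kappa(y)$ in the flow box, and $\psi=0$ elsewhere. Then $\psi\in C^2_c(O)$ and $\psi\to0$ in $C^{1+\alpha}$. So $\psi\in Z_k$ for small $\delta$.

The flow $\varphi^\psi_t$ of $X_\psi$ has return map $f$ and return time $\tau+\kappa$. Whenever $y$ and $fy$ are good,
$$b\big(\tau(y)+\kappa(y)+\Theta(y)-\Theta(fy)\big)=O(\delta^\varepsilon)\pmod{2\pi}.\tag{8.4}$$

### Step 4: the contradiction

Fix a $C^1$ function $a\ge0$ supported in $\varphi_{(-t_0,0)}\Sigma$, with $\int a\,d\mu>0$. Let $0\le\vartheta\le1$ be a cutoff on $\Sigma$ that vanishes near the coarse grid lines and equals $1$ at distance at least $\delta^{1+\varepsilon}$ from them. Define
$$u(\varphi_ty)=a(\varphi_ty)\,\vartheta(y)\,e^{ib(t+\Theta(y))}\qquad(y\in\Sigma,\ -t_0<t<0),$$
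and $u=0$ elsewhere. Then $\|u\|_{C^1}\le C\delta^{-2}$.

Choose $T\in[5k\log(1/\delta),\ 5k\log(1/\delta)+1]$ with $e^{ibT}=-1$. An orbit segment of length $T$ makes $O(\log(1/\delta))$ returns to $\Sigma$. Summing (8.4) over these returns and using (8.3), we obtain
$$\int\bar u\cdot u\circ\varphi_T^\psi\,d\mu_\psi=-\int a\cdot a\circ\varphi_T^\psi\,d\mu_\psi+o(1).$$
Since $\psi\in Z_k$, the left-hand side is $|\int u\,d\mu_\psi|^2+O(\delta)$. The right-hand side tends to $-(\int a\,d\mu)^2<0$. This contradiction proves Theorem C. ∎
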